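# Exact persistence asymptotics for integrated stable processes and their domains of attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Profeta and Simon proved that an integrated stable process keeps its sign up to time $t$ with probability of order $t^{-\theta}$. We prove exact asymptotics, with an explicit harmonic function and a power-saving error. We then show that the probability is regularly varying of index $-\theta$ for every random walk or Lévy process in the domain of attraction. Using a conformal welding identity, we compute the slowly varying factor under a condition that is necessary and sufficient for symmetric laws. In particular, the asymptotics $Cn^{-1/4}$ holds for all centred walks with finite variance.

## 1. Introduction

Let $L$ be a real Lévy process or a random walk, with $L_0=0$. For a walk, put $L_t=L_{\lceil t\rceil}$ and take time horizons to be integers. For $z=(x,y)\in\mathbb H=[0,\infty)\times\mathbb R$, let
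$$Y_t=y+L_t,\qquad X_t=x+\int_0^tY_u\,du,\qquad Z=(X,Y),$$
$$T=\inf\{t:X_t<0\},\qquad p_z(t)=\mathbb P_z(T\ge t).$$
For a walk, $p_z(n)=\mathbb P_z(X_1\ge0,\dots,X_n\ge0)$.

"Stable" means strictly $\alpha$-stable, $0<\alpha\le2$, with $\rho=\mathbb P(L_1<0)\in(0,1)$. This is the $\rho$ of [PS], where $X$ is kept negative instead. We normalise by $\mathbb Ee^{i\xi L_1}=e^{-\psi_0(\xi)}$, where
$$\psi_0(\xi)=|\xi|^\alpha e^{i\omega\operatorname{sgn}\xi},\qquad \omega=\pi\alpha(\rho-\tfrac12)\in(-\tfrac\pi2,\tfrac\pi2).$$
Put
$$\nu=\frac1{1+\alpha(1-\rho)},\qquad\theta=\rho\nu,\qquad\chi=\alpha\theta,\qquad\beta=\frac\pi2-\omega .$$
Then $\frac12\le\nu<1$, $0<\chi<\min(1,\alpha)$, and
$$1+\chi=(1+\alpha)\nu,\qquad \nu\beta=\pi(1-\chi)/2.\tag{1.1}$$

### Best previous results

* **Stable processes.** Profeta and Simon [PS, Theorem A] proved
$$p_z(t)\asymp t^{-\theta}\qquad\text{for } z\in\mathbb H_+:=\{x>0\}\cup\{x=0,\ y>0\}.\tag{1.2}$$
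Exact asymptotics are known for Brownian motion; see [GJW], which builds on work of McKean.
* **Centred walks with finite variance.** Dembo, Ding and Gao [DDG] proved the order $n^{-1/4}$. Denisov and Wachtel [DW] proved the asymptotics $Cn^{-1/4}$ under a moment of order $2+\delta$, and expected finite variance to suffice.
* **Walks with one light tail.** For certain such walks in a normal domain of attraction with $\alpha>1$, [DDG] gives the order $n^{-(\alpha-1)/(2\alpha)}$. Vysotsky [Vy] proved exact asymptotics for right-continuous and right-exponential walks under a series condition.

To my knowledge, exact asymptotics were not known for stable processes with $\alpha<2$. For walks attracted to a general stable law, even the exponent was open; the question is raised in [AS, §3.1].

### New results

For $n>0$ let $B_n(w)=2w^{n/2}\mathsf K_n(2\sqrt w)/\Gamma(n)$, where $\mathsf K_n$ is the modified Bessel function. Define on $\mathbb H$
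$$h(x,y)=\frac{\Gamma(1+\chi)}\pi\operatorname{Re}\int_0^\infty\Big(e^{i\xi y}B_\nu\Big(\frac{e^{-i\beta}x\xi^{1+\alpha}}{1+\alpha}\Big)-1\Big)\frac{d\xi}{(i\xi)^{1+\chi}},$$
and put $\|z\|=x^{1/(1+\alpha)}+|y|$.

**Theorem 1.** *Let $L$ be stable. Then $h>0$ on $\mathbb H_+$, and there are $c_*,\delta,C>0$ such that for all $z\in\mathbb H$ and $t>0$,*
$$\big|p_z(t)-c_*h(z)t^{-\theta}\big|\le C\big(\|z\|^\alpha/t\big)^{\theta+\delta}.$$

For the other results we assume only:

**(A)** For some $a_t\to\infty$, $L_t/a_t$ converges in law to the stable law with exponent $\psi_0$.

Call $z$ *viable* if $p_z(t)>0$ for all $t$. The origin is viable for walks and for compound Poisson processes, and $(R,R)$ is always viable for large $R$. Let $D_t(x,y)=(x/(ta_t),\,y/a_t)$.

**Theorem 2.** *Under (A) there is a slowly varying function $\ell$ such that, for every viable $z$,*
$$p_z(t)\sim\mathcal V(z)\,\ell(t)\,t^{-\theta},\qquad 0<\mathcal V(z)<\infty.$$
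*The law of $D_tZ_t$ given $T\ge t$ converges weakly to a law $\mu_*$ that depends only on $(\alpha,\rho)$. In Theorem 1, $c_*=1/\mu_*(h)$.*

To identify $\ell$, put $\psi(\xi)=1-\mathbb Ee^{i\xi L_1}$, $\Lambda_t=a_t^\alpha/t$, and
$$b(s)=b_1(s)+ib_2(s)=\log\Big(e^{-i\omega-(1+\alpha)s}\int_0^{e^s}\psi(\xi)\,d\xi\Big).$$
Under (A), both $b_2$ and $b'$ tend to $0$ at $-\infty$. Consider the condition
$$\int_{-\infty}^0\Big(b_2(s)^2+\int_0^1\frac{|b(s)-b(s-r)|^2}{r^2}\,dr\Big)ds<\infty.\tag{E}$$
It holds in particular if $b_2,b'\in L^2(-\infty,0)$.

**Theorem 3.** *Assume (A).*

*(i) If (E) holds, then for some $C\in(0,\infty)$,*
$$\ell(t)\sim C\,\Lambda_t^{\nu(1-\chi)/2-\theta}\exp\Big(-\frac{\nu(1+\chi)}\pi\int_{-\log a_t}^0b_2(s)\,ds\Big).$$

*(ii) If $L_1$ is symmetric, then $\ell(t)\Lambda_t^{\alpha/(2+\alpha)^2}$ has a limit in $(0,\infty]$. The limit is finite if and only if (E) holds.*

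**Corollary 4.** *Let $z$ be viable. Below, $C_z\in(0,\infty)$.*

*(a) If $\mathbb EL_1=0$ and $0<\mathbb EL_1^2<\infty$, then $p_z(t)\sim C_zt^{-1/4}$.*

*(b) If (A) holds and $\int_0^1|\psi(\xi)-c\psi_0(\xi)|\xi^{-1-\alpha}d\xi<\infty$ for some $c>0$, then $p_z(t)\sim C_zt^{-\theta}$.*

*(c) For each $\alpha<2$ there is a symmetric walk in the normal domain of attraction with $n^\theta p_z(n)\to\infty$.*

For walks, all results also hold for the event $\{X_1>0,\dots,X_n>0\}$, with the same proofs.

The proofs take (1.2) as an input. The use of positive association in persistence problems is standard; see [AD]. Conformal gluing is a classical tool for walks in a quadrant [FIM], and Section 7 is in the spirit of the Ahlfors–Warschawski estimates for strips [Wa].

## 2. Preliminaries

Fix $\chi<q<q'<\min(1,\alpha)$. Put $W(z)=1+|z|^q$, $W'(z)=1+|z|^{q'}$ and $\mathbf e=(1,1)$. We order $\mathbb R^2$ coordinatewise. Karamata's theorem and Potter's bounds [BGT] are used freely.

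The following consequences of (A) are standard:

* $a$ is regularly varying of index $1/\alpha$, and may be taken continuous and increasing.
* The functional limit theorem holds.
* $t\psi(\xi/a_t)\to\psi_0(\xi)$ locally uniformly.
* For $r<\alpha$,
$$\sup_{t\ge1}\mathbb E\sup_{u\le t}|L_u/a_t|^r<\infty.\tag{2.1}$$

In particular $\int_0^\xi\psi\sim\xi\psi(\xi)/(1+\alpha)$ as $\xi\downarrow0$. Hence
$$b_2(s),\,b'(s)\to0\quad(s\to-\infty),\qquad e^{b_1(-\log a_t)}\sim\Lambda_t/(1+\alpha).\tag{2.2}$$

For stable $L$ we take $a_t=t^{1/\alpha}$ and use three further facts:

* $Z_t$ has a bounded density, because its characteristic function is integrable.
* $T=0$ a.s. when $z=0$ [PS, §3], and hence whenever $z\notin\mathbb H_+$.
* On a bounded time interval, $L$ stays uniformly close to any given continuous path from $0$ with positive probability (the support theorem, see [Si]).

For $1\le s<t$ define
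$$K_{s,t}f(z)=\mathbb E_{D_s^{-1}z}\big[f(D_tZ_{t-s});\,T\ge t-s\big],$$
with $K_{s,t}f=0$ off $\mathbb H$. These kernels preserve nonnegative nondecreasing functions. The deterministic part of $D_tZ_{t-s}$ has norm at most $2|z|a_s/a_t$, so (2.1) gives
$$K_{s,t}W\le C+C(a_s/a_t)^qW,\tag{2.3}$$
and likewise for $W'$. In the stable case $K_{s,t}=Q_{t/s}$ depends only on $t/s$, and $Q_MQ_{M'}=Q_{MM'}$.

**Lemma 5.** *Let $z_n\to z$ in $\mathbb H$ and $s_n\to\infty$, and start $Z$ at $D_{s_n}^{-1}z_n$. Jointly with the rescaled path, $(T/s_n,Y_T/a_{s_n})$ converges in law to $(T,Y_T)$ for the stable process started at $z$.*

*Consequently, if $t_n/s_n\to M>1$ and $\sigma_n\Rightarrow\sigma$ are probability measures on $\mathbb H$, then $\sigma_nK_{s_n,t_n}\Rightarrow\sigma Q_M$.*

*Proof.* Consider the stable process, and let $0<r<r'$. The variable $\min_{[r,r']}X$ equals $X_r$ plus a function of $Y_r$ and later increments, so it has no atom. Taking $r,r'$ rational shows that $X>0$ on $(0,T)$ a.s.

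Thus, for $z\in\mathbb H_+$, $T$ is the first positive zero of $X$. It is predictable, so $Y$ is a.s. continuous at $T$. Also $\mathbb P_z(T=u)=0$ for $u>0$.

Realise the functional convergence almost surely. The rescaled integrals then converge locally uniformly, so $\limsup T/s_n$ is at most the limiting exit time. This settles the case $z\notin\mathbb H_+$.

For $z\in\mathbb H_+$, an exit near time $0$ is impossible for large $n$: either $x>0$, or the velocities are positive there. Positivity of the limit on $(0,T)$ now gives convergence of the exit times. Continuity of $Y$ at $T$ gives convergence of the exit velocities. ∎

## 3. Proof of Theorem 1

### 3.1. Harmonic functions

On each sector $|\arg w|\le\pi-\varepsilon$, the function $B_n$ is continuous with $B_n(0)=1$, and $B_n,B_n'$ are $O(e^{-c\sqrt{|w|}})$ at infinity. Put $F_n(x,w)=w^{-n}B_n(xw)$. For $\operatorname{Re}w>0$,
$$F_n(x,w)=\frac1{\Gamma(n)}\int_0^\infty u^{n-1}e^{-uw-x/u}\,du.$$
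By analytic continuation, for $x>0$ and $w\notin(-\infty,0]$,
$$\partial_x\partial_wF_n=F_n,\qquad\partial_xF_\nu=-\frac{\Gamma(1-\nu)}{\Gamma(\nu)}x^{\nu-1}B_{1-\nu}(xw).\tag{3.1}$$

Consider a Lévy process with exponent $\Psi$ and generator $\mathcal L$. Let $\mathcal G=y\partial_x+\mathcal L$ be the generator of $Z$, and let $\Phi(\xi)=-i\int_0^\xi\Psi$. Since $\mathcal Le^{i\xi y}=-\Psi(\xi)e^{i\xi y}$, (3.1) gives
$$\mathcal G\big[e^{i\xi y}F_n(x,\Phi(\xi)-w)\big]=-i\,\partial_\xi\big[e^{i\xi y}\,\partial_xF_n(x,\Phi(\xi)-w)\big].\tag{3.2}$$

In the stable case, $\Phi(\xi)=e^{-i\beta}\xi^{1+\alpha}/(1+\alpha)$ for $\xi>0$. By (1.1), $h$ is a constant multiple of
$$\int_{\mathbb R}\big(e^{i\xi y}F_\nu(x,\Phi(\xi))-\Phi(\xi)^{-\nu}\big)d\xi.$$
By (3.1), $B_\nu(w)-1=O(|w|^\nu)$. So the integral converges absolutely and $h$ is continuous on $\mathbb H$. A change of variable gives $h(r^{1+\alpha}x,ry)=r^\chi h(x,y)$, whence $|h|\le CW$. The formula $\int_0^\infty(e^{i\xi y}-1)\xi^{-1-\chi}d\xi=\Gamma(-\chi)(-iy)^\chi$ gives $h(0,y)=y_+^\chi$.

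For $x>0$ we may apply $\mathcal G$ under the integral. At infinity this follows from the decay of $B_\nu$. Near $\xi=0$ it follows because the integral of $|e^{i\xi u}-1-i\xi u1_{|u|\le1}|$ against the Lévy measure is $O(|\xi|^q)$.

By (3.1), the bracket on the right of (3.2), with $n=\nu$ and $w=0$, is continuous at $\xi=0$ and vanishes at infinity. Therefore $\mathcal Gh=0$ for $x>0$.

Apply Itô's formula until $X$ reaches $\varepsilon$, and let $\varepsilon\downarrow0$ using (2.1). This gives $\mathbb E_zh(Z_{t\wedge T})=h(z)$ for $x>0$. Since $Y_T\le0$, we have $h(Z_T)=0$. By homogeneity,
$$Q_Mh=M^{-\theta}h.\tag{3.3}$$
Lemma 5 and (2.3) extend this identity to $x=0$.

### 3.2. A spectral gap

Let $\mathcal B$ be the Banach space of complex Borel functions on $\mathbb H$ with finite norm $\sup|f|/W$.

*Continuity.* We claim that $z\mapsto Q_M(z,\cdot)$ is continuous in $W$-weighted total variation. Put $u=M-1$ and ignore the killing during $(u-\eta,u]$. The resulting kernel is the convolution of a weakly continuous family of measures with a fixed density, so it is continuous in total variation.

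The error has mass $\mathbb P_z(u-\eta\le T<u)$. By Lemma 5 and Dini's theorem, this tends to $0$ locally uniformly as $\eta\downarrow0$. Estimate (2.3) for $W'$ supplies the weight, and the claim follows. By Arzelà–Ascoli, $1_{\{W\le R\}}Q_M$ is therefore a compact operator on $\mathcal B$.

*Quasi-compactness.* Since $\theta<q/\alpha$, (2.3) allows us to fix $M_0$ such that $P=M_0^\theta Q_{M_0}$ satisfies $PW\le\frac12W+C$. For large $R$, the operator $1_{\{W>R\}}P$ has norm at most $3/4$. So $P$ has essential spectral radius at most $3/4$.

With $r=1+|z|$, monotonicity, scaling and (1.2) give
$$p_z(t)\le p_{\mathbf e}(tr^{-\alpha})\le Cr^\chi t^{-\theta}.$$
Thus $P^n1\le CW$, and $P^{n+1}W\le\frac12P^nW+CW$. Hence $P$ is power bounded.

It follows that
$$P^n=\sum_{|\lambda|=1}\lambda^n\Pi_\lambda+O(\varrho^n)$$
for some $\varrho<1$, with finitely many eigenprojections $\Pi_\lambda$.

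*The peripheral spectrum.* The projection $\Pi=\Pi_1$ is the norm limit of the Cesàro means of $P^n$, so it is a nonnegative kernel. The function $H=\Pi1$ is nondecreasing, and it is positive on $\mathbb H_+$ by (1.2).

The probability measure $\mu_*=\Pi(\mathbf e,\cdot)/H(\mathbf e)$ satisfies $\mu_*P=\mu_*$, so it has a bounded density. By the support theorem, $P(z,\cdot)$ has support $\mathbb H$ whenever $x>0$. Hence so does $\mu_*$.

Suppose that $Pf=\lambda f$ with $|\lambda|=1$ and $f\ne0$. Then $f$ and $P|f|$ are continuous, and $P|f|\ge|f|$. Integrating against $\mu_*$ shows that equality holds everywhere. Equality at $\mathbf e$ forces $f$ to have constant argument. Hence $\lambda=1$ and $\mu_*(f)\ne0$.

So $1$ is the only peripheral eigenvalue. Its eigenspace is one-dimensional, because $\mu_*$ is injective on it. Thus $\Pi f=\mu_*(f)H$.

By (3.3), $h=\mu_*(h)H$, and $\mu_*(h)>0$ because $h(0,1)=1$. Write $M=M'M_0^n$ with $M'\in[M_0,M_0^2)$ and use (3.3) again. For some $\delta\in(0,1]$ we obtain
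$$\big|M^\theta Q_Mf-\mu_*(f)H\big|\le CM^{-\delta}\|f\|_{\mathcal B}\,W,\qquad H=h/\mu_*(h).\tag{3.4}$$

Taking $f=1$ and $M=t+1$ proves Theorem 1 for $\|z\|=1$ and $t\ge1$. For $\|z\|=1$ and $t\le1$ the bound is trivial. Scaling gives the general case. ∎

## 4. Proof of Theorem 2

Fix a viable $z$. Write $p=p_z$, and let $\mu_t$ be the law of $D_tZ_t$ given $T\ge t$. The Markov property reads
$$p(t)\mu_t=p(s)\mu_sK_{s,t}.\tag{4.1}$$

**Step 1: separation from the boundary.** Any finite family of values of $X$ and $Y$ is a limit of nondecreasing functions of independent increments. Such a family is associated [EPW], meaning that increasing events are positively correlated. Approximating survival by constraints at finitely many times gives, for large $s$,
$$\mu_s\{\zeta:\zeta\ge\mathbf e\}\ge\mathbb P_z(D_sZ_s\ge\mathbf e)\ge c_0>0.\tag{4.2}$$
Consequently, for large $s$ and all $u$,
$$p(s+u)\ge c_0\,p(s)\,p_{D_s^{-1}\mathbf e}(u).\tag{4.3}$$

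**Step 2: tightness.** Let $s=\lfloor t/M\rfloor$. By (4.3), Lemma 5 and (1.2), $\liminf p(t)/p(s)\ge cM^{-\theta}$, with $c$ independent of $M$. So (4.1) and (2.3) give
$$\mu_t(W')\le CM^\theta+CM^{\theta-q'/\alpha}\mu_s(W')\qquad(t\ge t_0(M)).$$
Choose $M$ so that the last coefficient is at most $1/2$, and iterate. This yields
$$\sup_{t\ge1}\mu_t(W')<\infty.\tag{4.4}$$

**Step 3: regular variation and the limit law.** Fix $\lambda\ge1$, a bounded continuous $f$, and $M>1$. Every sequence $t\to\infty$ has a subsequence along which $\mu_{\lfloor t/M\rfloor}\Rightarrow\sigma$. By (4.4) and (4.2), $\sigma(W)\le C$ and $\sigma(H)\ge c_0H(\mathbf e)$, uniformly in $M$.

Along this subsequence, Lemma 5 and (3.4) give
$$\frac{p(\lambda t)}{p(t)}\mu_{\lambda t}(f)\longrightarrow\frac{\sigma Q_{\lambda M}f}{\sigma Q_M1}=\lambda^{-\theta}\mu_*(f)+O(M^{-\delta}),$$
where $\lambda t$ is rounded for walks. Since $M$ is arbitrary, $p$ is regularly varying of index $-\theta$, and $\mu_t\Rightarrow\mu_*$.

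**Step 4: monotone test functions.** Let $\mathcal M$ be the set of nondecreasing Borel functions on $\mathbb R^2$ with $0\le f\le W$.

**Lemma 6.** *Let $0<\varepsilon<1$. Suppose that $\sigma(W')\le C$ and that $\sigma$ gives mass at most $C\varepsilon^2$ to each square of side $\varepsilon$. Then, uniformly in $f\in\mathcal M$,*
$$\int\big(f(\zeta+\varepsilon\mathbf e)-f(\zeta-\varepsilon\mathbf e)\big)\sigma(d\zeta)\le C'\varepsilon^c,$$
*where $C',c>0$ depend only on $C,q,q'$.*

*Proof.* On a cell $g+[0,\varepsilon]^2$ with $g\in\varepsilon\mathbb Z^2$, the integrand is at most $f(g+2\varepsilon\mathbf e)-f(g-\varepsilon\mathbf e)$. These bounds telescope along each of the $O(R/\varepsilon)$ diagonals meeting $[-R,R]^2$. That square therefore contributes $O(R^{1+q}\varepsilon)$. Its complement contributes $O(R^{q-q'})$. Take $R=\varepsilon^{-1/3}$. ∎

For $f\in\mathcal M$, let $f^\pm(\zeta)$ be the average of $f$ over $\zeta\pm[0,\varepsilon]^2$. Then $f^-\le f\le f^+$. For fixed $\varepsilon$, the functions $f^\pm$ form a locally equicontinuous family bounded by $CW$. Lemma 6 gives $\mu_*(f^+-f^-)\le C\varepsilon^c$. With (4.4), this proves
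$$\sup_{f\in\mathcal M}|\mu_s(f)-\mu_*(f)|\to0.\tag{4.5}$$

**Step 5: the starting point.** Put $f_{s,t}=\frac{p(s)}{p(t)}K_{s,t}1$ for $s<t$, and $f_{t,t}=1_{\mathbb H}$. Let $s$ be large. Given $\zeta\in\mathbb H$, choose $r\ge s$ with
$$1+|\zeta|\le a_r/a_s\le2(1+|\zeta|).$$
Then $D_s^{-1}\zeta\le D_r^{-1}\mathbf e$, so (4.3) gives
$$p(t)\ge p(r+t-s)\ge c_0\,p(r)\,K_{s,t}1(\zeta).$$
By Potter's bounds, $p(s)/p(r)\le C(a_r/a_s)^q$. Hence $f_{s,t}/C\in\mathcal M$.

Since $\mu_s(f_{s,t})=1$, (4.5) implies
$$\mu_*(f_{s,t})\to1\quad\text{as }s\to\infty,\text{ uniformly in }t\ge s.\tag{4.6}$$
Let $z'$ be another viable point, with corresponding $p'$ and $\mu'_s$. By (4.5) and (4.6),
$$\frac{p'(t)/p(t)}{p'(s)/p(s)}=\mu'_s(f_{s,t})\to1$$
uniformly in $t\ge s$. So $\log(p'/p)$ satisfies the Cauchy criterion at infinity. This completes the proof. ∎

## 5. Reduction to an exit velocity

Let $N$ be an independent Poisson process of rate one, and put $\tilde L_t=L_{N_t}$. This compound Poisson process has exponent $\psi$, and satisfies (A) with the same $a_t$. Tildes refer to $\tilde L$, and $\tilde p,\tilde\mu_t$ refer to the starting point $0$.

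**Proposition 7.** *The ratio $\tilde p(t)/p(t)$ has a limit in $(0,\infty)$.*

*Proof.* Write $K=K_{t,2t}$ and $\tilde K=\tilde K_{t,2t}$. We first show that
$$\sup_{f\in\mathcal M}\big|\tilde\mu_t(\tilde Kf-Kf)\big|\le Ct^{-c}.\tag{5.1}$$

*Coupling.* Put $\varepsilon=t^{-q/(12\alpha)}$ and $d_u=|\tilde L_u-L_u|/a_t$. For $u\le t$, condition on $N_u$ and use (2.1) together with $a_v\le Cv^{4/(3\alpha)}$:
$$\mathbb Ed_u^q\le Ca_t^{-q}\,\mathbb E(|N_u-u|+2)^{4q/(3\alpha)}\le Ca_t^{-q}t^{2q/(3\alpha)}\le C\varepsilon^3.$$
By (2.1), $\sup_{u\le t}d_u\le1/\varepsilon$ outside an event of probability $O(\varepsilon^q)$. When this bound holds, $d_u\le d_u^q/\varepsilon$. Markov's inequality now shows that
$$d_t+\frac1t\int_0^td_u\,du\le\varepsilon$$
outside an event of probability $O(\varepsilon^q)$.

When the last inequality holds, $\tilde Z$ started at $D_t^{-1}\zeta$ lies between the copies of $Z$ started at $D_t^{-1}(\zeta\pm\varepsilon\mathbf e)$. This is true of the first coordinate throughout $[0,t]$, and of the second at time $t$. We bound the exceptional event by Hölder's inequality and (2.3) for $W'$. This gives
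$$|\tilde Kf-Kf|(\zeta)\le Kf(\zeta+\varepsilon\mathbf e)-Kf(\zeta-\varepsilon\mathbf e)+Ct^{-c}W(\zeta).$$
Since $Kf/C\in\mathcal M$, (5.1) follows once Lemma 6 is shown to apply to $\tilde\mu_t$.

*Concentration.* By (4.1) and regular variation, $\tilde\mu_t$ is at most a constant times a mixture of translates of the law of $D_t\tilde Z_{t/2}$ under $\mathbb P_0$. The characteristic function of this law has modulus
$$\exp\Big(-t\int_0^{1/2}\operatorname{Re}\psi\Big(\frac{\xi+kr}{a_t}\Big)dr\Big).$$
By Potter's bounds, this is at most $C\exp(-c|(k,\xi)|^{\alpha/2})$ for $|(k,\xi)|\le1/\varepsilon=o(a_t)$.

Esseen's inequality [Es] bounds the mass of a square of side $\varepsilon$ by $C\varepsilon^2$ times the integral of this modulus over that ball. So Lemma 6 applies, and (5.1) holds.

*Iteration.* For $k\le n$ put
$$R_k=\tilde p(2^k)/p(2^k),\qquad f_k=f_{2^k,2^n},\qquad I_k=R_k\,\tilde\mu_{2^k}(f_k).$$
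Then $I_n=R_n$. By (4.5) for $\tilde L$ and (4.6), $I_k/R_k\to1$ as $k\to\infty$, uniformly in $n$. By (4.1) and (5.1) with $t=2^k$,
$$I_{k+1}-I_k=\frac{\tilde p(2^k)}{p(2^{k+1})}\,\tilde\mu_{2^k}\big(\tilde Kf_{k+1}-Kf_{k+1}\big)=O(2^{-ck})\,I_k.$$
Hence $R_n/R_k\to1$ as $k\to\infty$, uniformly in $n\ge k$. So $R_k$ converges in $(0,\infty)$. Since $\tilde p/p$ is slowly varying, the proposition follows. ∎

From now on $Z$ is driven by $\tilde L$, and we drop the tildes. Since $T<\infty$ and $Y_T\le0$ a.s., we may define
$$\kappa(\lambda)=1-\mathbb E_0e^{\lambda Y_T},\qquad\operatorname{Re}\lambda\ge0.$$

**Proposition 8.** *The ratio $\kappa(1/a_t)/p(t)$ has a limit in $(0,\infty)$.*

*Proof.* Let $\varphi(y)=1-e^{-|y|}\le|y|^q$. For $s\ge1$, the Markov property, (2.1) and (4.4) give
$$\mathbb E_0[\varphi(Y_T/a_t);\,s\le T<2s]\le Cp(s)(a_s/a_t)^q.$$
The event $\{T<2\}$ contributes $O(a_t^{-q})=o(p(t))$. The function $p(s)a_s^q$ is regularly varying with positive index. Summing over dyadic scales therefore gives
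$$\limsup_{t\to\infty}\frac{\mathbb E_0[\varphi(Y_T/a_t);\,T<\eta t]}{p(t)}\le C\eta^{q/\alpha-\theta}.$$
By Theorem 2 and Lemma 5,
$$\frac{\mathbb E_0[\varphi(Y_T/a_t);\,T\ge\eta t]}{p(t)}\longrightarrow\eta^{-\theta}\,\mathbb E^{\rm stable}_{\mu_*}\varphi(\eta^{1/\alpha}Y_T).$$
This limit is finite, and it is positive by the support theorem. So the upper and lower limits of $\kappa(1/a_t)/p(t)$ are finite and positive, and differ by at most $C\eta^{q/\alpha-\theta}$. Let $\eta\downarrow0$. ∎

Thus $\kappa$ is regularly varying at $0$ with index $\chi\in(0,1)$. Equivalently, $-Y_T$ is attracted to the positive $\chi$-stable law. Hence
$$\kappa(r\lambda)/\kappa(r)\to\lambda^\chi\quad(r\downarrow0),\qquad\text{uniformly for }|\lambda|=1,\ \operatorname{Re}\lambda\ge0.\tag{5.2}$$

## 6. The welding identity

Let $\Phi(\xi)=-i\int_0^\xi\psi$. The function $\operatorname{Re}\psi$ is nonnegative with isolated zeros, so $\operatorname{Im}\Phi$ is strictly decreasing. Also $\Phi(\xi)\sim-ic\xi$ as $|\xi|\to\infty$, where $c>0$ is the rate of nonzero jumps.

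The curve $\mathcal C=\Phi(\mathbb R)$ therefore meets each horizontal line once. It passes through $0$ and is symmetric about the real axis. Let $\Omega_-$ and $\Omega_+$ be the domains to its left and right.

Put $\mathsf f(\lambda)=\int_0^\lambda\kappa$. By (5.2), $\mathsf f(\lambda)\sim\lambda\kappa(\lambda)/(1+\chi)$ as $\lambda\to0$ in the closed right half-plane.

**Proposition 9.** *There is a holomorphic function $\mathsf g$ on $\Omega_+$, real on $(0,\infty)$, with the following properties. Near the origin, $\mathsf g'$ extends continuously to $\mathcal C\setminus\{0\}$, and*
$$\mathsf g(\Phi(\xi))=-\mathsf f(i\xi)\qquad\text{for small }\xi\ne0.\tag{6.1}$$
*Moreover, for a positive slowly varying $l$, uniformly as $w\to0$ in $\overline{\Omega_+}$,*
$$\mathsf g'(w)\sim l(|w|)w^{\nu-1},\qquad\mathsf g(w)\sim l(|w|)w^\nu/\nu.\tag{6.2}$$

*Proof.* **An orthogonality relation.** Let $w\in\Omega_-$. The points $\Phi(\xi)-w$ stay away from $0$ and lie in a sector $|\arg|\le\pi-\varepsilon$. Hence
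$$A(x,y)=\int_{\mathbb R}e^{i\xi y}F_2(x,\Phi(\xi)-w)\,d\xi$$
is bounded and continuous on $\mathbb H$. By (3.2), $\mathcal GA=0$ for $x>0$.

Start from $x>0$. At the first zero of $X$, the piecewise constant process $Y$ is negative and a.s. does not jump, so that zero is $T$. Optional stopping gives $A(z)=\mathbb E_zA(Z_T)$.

This identity extends to $z=(0,y)$ with $y>0$, by the Markov property at a time tending to $0$. It is trivial for $y<0$. It holds at the origin too, by conditioning on the first nonzero jump, because
$$\mathcal LA(0,0)=-i\int_{\mathbb R}\frac{\Phi'(\xi)}{(\Phi(\xi)-w)^2}\,d\xi=0.$$
At the origin the identity reads
$$\int_{\mathbb R}\frac{\kappa(i\xi)}{(\Phi(\xi)-w)^2}\,d\xi=0,\qquad w\in\Omega_-.\tag{6.3}$$

**A Cauchy integral.** Define $\gamma$ on $\mathcal C$, off a discrete set, by $\gamma(\Phi(\xi))=\kappa(i\xi)/\psi(\xi)$. Thus $\gamma(\zeta)\,d\zeta=-i\kappa(i\xi)\,d\xi$. Orient $\mathcal C$ by increasing $\xi$. For $w\in\Omega_+$ and $w'\in\Omega_-$ put
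$$G(w)=\int_{\mathcal C}\gamma(\zeta)\mathcal P(\zeta)\,d\zeta,\qquad\mathcal P(\zeta)=\frac1{2\pi i}\Big(\frac1{\zeta-w}-\frac1{\zeta-w'}\Big).$$
By (6.3), $G(w)$ does not depend on $w'$. So $G$ is holomorphic, and by symmetry it is real on $(0,\infty)$. Since $(-\infty,0)\subset\Omega_-$, Cauchy's formula gives
$$\int_{\mathcal C}\mathcal P\,d\zeta=1,\qquad\int_{\mathcal C}\zeta^{\nu-1}\mathcal P\,d\zeta=w^{\nu-1}.\tag{6.4}$$

Because $\arg\psi(\xi)\to\omega$ as $\xi\downarrow0$, a small arc $\mathcal C_0$ around $0$ is a Lipschitz graph over the imaginary axis. Write a small $w\in\Omega_+$ as $\zeta_0+d$, with $\zeta_0\in\mathcal C_0$ and $d>0$, and choose $w'=\zeta_0-d$. Then $|w|\asymp d+|\zeta_0|$, and
$$|\mathcal P(\zeta)|\le\frac{Cd}{d^2+|\zeta-\zeta_0|^2}\qquad(\zeta\in\mathcal C_0).\tag{6.5}$$
The rest of $\mathcal C$ contributes $O(d)$ to $G(w)$ and to both integrals in (6.4). So $\mathcal P$ is an approximate identity, and $G$ has continuous boundary values $\gamma$ at all small nonzero points of $\mathcal C$.

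**Behaviour at the origin.** As $\xi\downarrow0$, the argument of $\kappa(i\xi)/\psi(\xi)$ tends to $\pi\chi/2-\omega=(1-\nu)\beta$. Its modulus is regularly varying of index $\chi-\alpha=(1+\alpha)(\nu-1)$. Therefore $\gamma(\zeta)\sim l(|\zeta|)\zeta^{\nu-1}$ for a positive slowly varying $l$.

Since $-\frac12\le\nu-1<0$, Potter's bounds give, uniformly in $\zeta\in\mathcal C_0$ as $w\to0$,
$$|\gamma(\zeta)-l(|w|)\zeta^{\nu-1}|=o\big(l(|w|)|w|^{\nu-1}\big)\big(1+|\zeta/w|^{-3/4}\big).$$
By (6.5), $\int_{\mathcal C_0}|\mathcal P||d\zeta|\le C$, and $|\mathcal P|\le C/|w|$ on $\{|\zeta|\le c|w|\}$. Hence
$$\int_{\mathcal C_0}\big(1+|\zeta/w|^{-3/4}\big)|\mathcal P||d\zeta|\le C.$$
Together with (6.4), this proves $G(w)\sim l(|w|)w^{\nu-1}$.

Let $\mathsf g$ be the primitive of $G$ with $\mathsf g(0+)=0$. Integrating along the positive axis and then along circular arcs gives (6.2). Finally, $\mathsf g(\Phi(\xi))+\mathsf f(i\xi)$ has zero derivative and tends to $0$ as $\xi\to0$. This gives (6.1). ∎

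## 7. The slowly varying factor

### Proof of Theorem 3

**Coordinates.** Write $\log\Phi(e^s)=m(s)-in(s)$, so that
$$m=(1+\alpha)s+b_1,\qquad n=\beta-b_2.$$
Fix a sufficiently negative $s_0$. On $\Sigma=(-\infty,s_0]\times[0,1]$ define
$$U(s,r)=\log\frac{\mathsf f(\lambda)}{\lambda^{1+\chi}}\bigg|_{\lambda=e^{s+i\pi r/2}},\qquad V(s,r)=\log\frac{\mathsf g(w)}{w^\nu}\bigg|_{w=e^{m(s)-irn(s)}}.$$
Write $U=U_1+iU_2$ and $V=V_1+iV_2$.

Both functions are $C^1$, and $U_2=V_2=0$ on $r=0$. By (2.2), (5.2) and (6.2), the quantities $U_2,V_2,\nabla U,\nabla V$ tend to $0$ uniformly as $s\to-\infty$. By (1.1), $\Phi(e^s)^\nu=-(ie^s)^{1+\chi}e^{\nu b(s)}$. So (6.1) becomes
$$U(s,1)-V(s,1)=\nu b(s).\tag{7.1}$$

Write $F\simeq G$ if $F(s)-G(s)$ has a finite limit as $s\to-\infty$. Outside double integrals, functions on $\Sigma$ are evaluated at $r=1$. Put
$$[A,B](s)=\int_s^{s_0}A\,\partial_sB,\qquad\Sigma_s=[s,s_0]\times[0,1].$$
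Suppose that $A,B$ are real $C^1$ functions on $\Sigma$, that $A=0$ on $r=0$, that $A\to0$ at $-\infty$, and that $\nabla B$ is bounded. Stokes' formula then gives
$$[A,B]\simeq\iint_{\Sigma_s}(\partial_rA\,\partial_sB-\partial_sA\,\partial_rB).\tag{7.2}$$

**An energy identity.** The function $U$ is holomorphic in $s+i\pi r/2$, and $V$ is holomorphic in $m-irn$. Both changes of variable have bounded distortion, and the second reverses orientation. Hence the Jacobians satisfy $\operatorname{Jac}U\asymp|\nabla U|^2$ and $-\operatorname{Jac}V\asymp|\nabla V|^2$. Put
$$\mathcal E(s)=\iint_{\Sigma_s}(\operatorname{Jac}U-\operatorname{Jac}V)\asymp\iint_{\Sigma_s}\big(|\nabla U|^2+|\nabla V|^2\big).$$
By (7.2) and (7.1),
$$\mathcal E\simeq[U_2,U_1]-[V_2,V_1]=\nu[b_2,U_1]+\nu[V_2,b_1].\tag{7.3}$$

**A linear identity.** Take the imaginary part of Cauchy's theorem $\oint_{\partial\Sigma_s}V\,d(m-irn)=0$. The side $r=0$ contributes nothing. Since $\nabla V\to0$, we obtain
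$$\int_s^{s_0}(V_2m'-V_1n')-nV_1\simeq0.$$
Integrating by parts turns this into
$$(1+\alpha)\int_s^{s_0}V_2-\beta V_1+[V_2,b_1]-[b_2,V_1]\simeq0.$$
The same argument for $U$ gives $\int_s^{s_0}U_2+\frac\pi2U_1\simeq0$.

Substitute (7.1) and use $(1+\alpha)\pi/2+\beta=\pi/\nu$. The result is
$$U_1\simeq\frac{\nu(1-\chi)}2\,b_1-\frac{\nu(1+\chi)}\pi\int_s^{s_0}b_2+\frac\nu\pi\big([V_2,b_1]-[b_2,V_1]\big).\tag{7.4}$$

On the other hand, $e^{U_1(s,1)}\sim\kappa(e^s)e^{-\chi s}/(1+\chi)$ and $a_t^{-\chi}=t^{-\theta}\Lambda_t^{-\theta}$. Propositions 7 and 8 therefore give
$$\ell(t)\sim C\Lambda_t^{-\theta}\exp U_1(-\log a_t,1).\tag{7.5}$$

**Proof of (i).** Extend $b$ to $\Sigma$ by $\hat b(s,r)=\int_0^1b(s-(1-r)v)\,dv$. With $\tau=1-r$,
$$|\nabla\hat b|\le2\,\frac{|b(s)-b(s-\tau)|}\tau+\frac1\tau\int_0^\tau\frac{|b(s)-b(s-v)|}v\,dv.$$
By Hardy's inequality and (E), the functions $\hat b_1$ and $r\hat b_2$ have square-integrable gradients on $\Sigma$. Use them in (7.2) as extensions of $b_1$ and $b_2$.

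Then (7.3) and Cauchy–Schwarz give $\mathcal E\le C+C\sqrt{\mathcal E}$, so $\mathcal E$ is bounded. By (7.2) again, both brackets in (7.4) converge. Now (7.4), (7.5) and (2.2) prove (i).

**Proof of (ii).** Here $b_2=0$ and $\rho=1/2$. So (7.3) and (7.4) give
$$U_1\simeq\frac2{(2+\alpha)^2}\,b_1+\frac{\mathcal E}\pi.$$
Since $\theta=1/(2+\alpha)$, (7.5) becomes
$$\ell(t)\,\Lambda_t^{\alpha/(2+\alpha)^2}\sim C\exp\big(\mathcal E(-\log a_t)/\pi\big).$$
The right side is nondecreasing in $t$, and we have just seen that it is bounded under (E).

Conversely, suppose that $\mathcal E$ is bounded. The $H^1$ trace inequality, summed over overlapping rectangles of fixed size, gives
$$\int_{-\infty}^{s_0}\int_0^1\frac{|U(s,1)-U(s-r,1)|^2}{r^2}\,dr\,ds\le C\iint_\Sigma|\nabla U|^2<\infty,$$
and likewise for $V$. By (7.1), (E) holds. ∎

### Proof of Corollary 4

Suppose that $b_2$ and $b'$ are integrable at $-\infty$. They are bounded, so (E) holds. By (2.2) and Theorem 3, $\ell$ then converges in $(0,\infty)$. For (a) and (b) it therefore suffices to check this integrability. Put $A=e^b$ and $\xi=e^s$, so that
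$$A'=\psi(\xi)/\psi_0(\xi)-(1+\alpha)A.$$
Below, $L$ is again the original process.

(a) Condition (A) holds with $\alpha=2$, $\omega=0$ and $\theta=1/4$. We have $\psi(\xi)=\mathbb E[1+i\xi L_1-e^{i\xi L_1}]$, and $A\to\mathbb EL_1^2/6$. The quadratic Taylor terms cancel in $A'$ and do not appear in $\operatorname{Im}A$. Therefore
$$|A'|+|\operatorname{Im}A|\le C\xi^{-2}\,\mathbb E\min\big(|\xi L_1|^3,|\xi L_1|\big).$$
The integral of the right side against $d\xi/\xi$ is at most $C\,\mathbb EL_1^2$.

(b) The function $A-c/(1+\alpha)$ is the convolution of $\psi(e^s)/\psi_0(e^s)-c$ with $e^{-(1+\alpha)s}1_{s>0}$. Hence both it and $A'$ are integrable at $-\infty$. It follows that $A\to c/(1+\alpha)$, and that $b_2$ and $b'$ are integrable.

(c) Take a symmetric step density equal to $|x|^{-1-\alpha}k(\log|x|)$ for $|x|\ge x_0$, where $x_0$ is large and $k(v)=1+v^{-1/2}\sin v$. Since $k\to1$, the walk is in the normal domain of attraction. We have
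$$e^{b(s)}=2\int_{x_0e^s}^\infty\Big(1-\frac{\sin u}u\Big)k(\log u-s)\frac{du}{u^{1+\alpha}}+O(e^{(2-\alpha)s}).$$
Expanding $k$ gives
$$b(s)=c_1+c_2|s|^{-1/2}\sin(s+c_3)+O(1/|s|).$$
Here $c_2\ne0$, because
$$\int_0^\infty\Big(1-\frac{\sin u}u\Big)u^{-1-\alpha+i}\,du=-\frac{\Gamma(i-\alpha)\cos(\pi(\alpha-i)/2)}{1+\alpha-i}\ne0.$$
So the part $r\in[\frac12,1]$ of the integral in (E) diverges. Since $\Lambda_t$ converges to a positive constant, Theorem 3(ii) gives $\ell(n)\to\infty$. ∎
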